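# Unconditional relaxation to equilibrium for the Boltzmann equation with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove rates of convergence to equilibrium for the periodic hard-sphere Boltzmann equation, with no smallness assumption and no a priori bound on the solution. In one space dimension, every solution with bounded, polynomially decaying data converges exponentially to its Maxwellian. In three dimensions, every DiPerna–Lions solution with initial relative entropy $H_0$ spends a total time at most $\exp(C(1+H_0)/\delta)$ at squared Hellinger distance more than $\delta$ from the global Maxwellians. The exponential dependence on $H_0$ is necessary. For a gas in a thermal medium, the entropy decays exponentially at a rate independent of the data and of the collision strength.

## 1. Introduction

### 1.1 Setting

Let $\mathbb T=\mathbb R/\mathbb Z$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. The hard-sphere Boltzmann equation on $\mathbb T^3\times\mathbb R^3$ is
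$$\partial_tf+v\cdot\nabla_xf=Q(f,f)=Q^+(f,f)-\nu_ff,\tag{1.1}$$
where
$$Q^+(f,h)=\iint B\,f(v')h(v_*')\,d\sigma\,dv_*,\qquad \nu_f=\int B\,f(v_*)\,dv_*,\qquad B=\kappa|v-v_*|.$$
Here $\kappa>0$, $d\sigma$ is the uniform probability on $S^2$, and $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$. The form $Q^+$ is symmetric. The relative entropy and its production are
$$H(f)=\iint f\log\frac fM,\qquad D(f)=\frac14\int B\,(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\sigma\,dv_*\,dv\,dx.$$

We write $H_0=H(f_0)$. A datum $f_0\ge0$ is *normalized* if $\iint(1,v,|v|^2)f_0=(1,0,3)$. Since $\kappa$ is arbitrary, scaling and Galilean invariance reduce any datum on any cubic torus to this case.

An *admissible solution* with normalized datum is a nonnegative $f\in C([0,\infty);L^1)$ such that:

* it solves (1.1) in integrated form along almost every characteristic, with gain and loss locally integrable there (this is equivalent to being a renormalized solution);
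* it conserves mass and momentum, and $\iint|v|^2f(t)\le3$;
* $H(f(t))+\int_0^tD\le H_0$ for all $t$.

DiPerna and Lions [DL] proved that such solutions exist whenever $H_0<\infty$.

### 1.2 What was known

Fröhlich and Gang [FG] proved exponential convergence for (1.1) coupled to a thermal medium, for smooth data and sufficiently small $\kappa$. They pointed to the conjecture of exponential convergence for (1.1) itself as the next goal. The best results I know of are the following.

* **Perturbative data.** Exponential convergence holds near equilibrium [Uk, GMM], near spatially homogeneous data [AEP, GMM], and for large amplitudes under integral smallness conditions [DHWY].
* **Conditional results.** Desvillettes and Villani [DV] obtained the rate $O(t^{-\infty})$, assuming uniform smoothness, decay and positivity of the solution. Gualdani, Mischler and Mouhot [GMM] made the rate exponential. He, Jiang, Kim, Lee and Park [HJKLP] and Lee [Le] replaced smoothness by weighted $L^1_vL^\infty_x$ or pointwise bounds. These bounds are still assumed uniformly in time.
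* **Renormalized solutions.** These converge to Maxwellians along subsequences of times [De, Li]. The proofs use compactness and give no rate.
* **One space dimension.** Zhu [Zh] proved global well-posedness for large data, with a weighted $L^\infty$ bound that grows like $e^{Ct}$. The conditional theorems do not apply with this bound.
* **Thermal media.** Bisi, Cañizo and Lods [BCL] treat any collision strength, but only in the spatially homogeneous case. Evans and Pilakoutas [EP] treat an inhomogeneous thermostatted model, with a coupling that is small depending on the data.

### 1.3 Results

The first theorem proves the conjecture for arbitrarily large data that depend on one space variable.

**Theorem 1.** *Let $p>6$, and let $f_0(x_1,v)$ be normalized with $\|\langle v\rangle^pf_0\|_\infty\le A$. Then the global solution of (1.1) satisfies*
$$\sup_{t\ge0}\|\langle v\rangle^pf(t)\|_\infty\le C,\qquad \|f(t)-M\|_{L^1}+\|f(t)-M\|_{L^\infty}+H(f(t))\le Ce^{-\lambda t}.$$
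*Here $\lambda>0$ depends only on $\kappa$, and $C$ depends only on $\kappa,p,A$.*

The second theorem gives a rate in three dimensions. Let
$$\mathcal G=\{a\,(2\pi\theta)^{-3/4}e^{-|v-u|^2/4\theta}:\ a\ge0,\ u\in\mathbb R^3,\ \theta>0\}$$
be the set of square roots of Maxwellians, and put
$$\mathcal E(t)=\inf_{m\in\mathcal G}\iint\big(\sqrt{f(t,x,v)}-m(v)\big)^2dx\,dv\in[0,1].$$

**Theorem 2.** *Let $f$ be any admissible solution on $\mathbb T^3\times\mathbb R^3$.*

*(i) With $C=C(\kappa)$, for all $0<\delta\le1$,*
$$\big|\{t\ge0:\mathcal E(t)>\delta\}\big|\le CH_0\,\delta^{-8}e^{CH_0/\delta}.$$
*In particular $\frac1t\int_0^t\mathcal E\le C(1+H_0)/\log t$ for $t\ge2$.*

*(ii) If $f$ conserves energy and $\sup_t\iint|v|^kf\le A$ for some $k>2$, then*
$$\|f(t)-M\|_{L^1}\le C_{k,A}\,\mathcal E(t)^{(k-2)/2k}.$$

*(iii) If $\sup_t\iint f^r\le A$ for some $r>1$, the bound in (i) can be replaced by $C_{\kappa,r,A}H_0\,\delta^{-8-2/(r-1)}$.*

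No selection of solutions is involved. This matters because nonuniqueness of renormalized solutions has been announced [OA].

By (i), the relaxation time is at most exponential in the initial entropy. It can really be that long.

**Theorem 3.** *For every sufficiently large $h$ there is a smooth normalized datum $f_0(x_1,v)$, compactly supported in $v$ and with $H_0\le h$, such that every admissible solution satisfies $\mathcal E(t)\ge3/4$ for $0\le t\le c(\kappa)\,e^{h/7}$.*

Finally, consider the equation of [FG] in our units:
$$\partial_tf+v\cdot\nabla_xf=Q(f,f)+\int k(v,w)\big(M(v)f(w)-M(w)f(v)\big)dw,\tag{1.2}$$
where $k$ is symmetric and $0<k_0\le k(v,w)\le k_1\langle v-w\rangle$.

**Theorem 4.** *There is $\lambda=\lambda(k_0,k_1)>0$ such that, for every $\kappa\ge0$ and every probability density $f_0$ on $\mathbb T^3\times\mathbb R^3$ with $H_0<\infty$,*
$$\tfrac12\|f(t)-M\|_{L^1}^2\le H(f(t))\le e^{1-\lambda t}H_0 .$$
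*This holds for:*

*(a) every solution of (1.2) that satisfies the local balance laws of mass and momentum and the entropy inequality between any two times;*

*(b) every global solution obtained from the DiPerna–Lions approximation.*

Thus the worst-case relaxation time is $O(\log H_0)$ with a medium and $e^{\Theta(H_0)}$ without one.

**What is not proved.** For (1.1) in three dimensions I do not prove global regularity, conservation of energy, or exponential convergence. The nearest Maxwellian in Theorem 2(i) may depend on time. Theorem 3 concerns the dependence on $H_0$, not on $\delta$.

### 1.4 Two elementary bounds

The function $f\log(f/M)-f+M$ is nonnegative, and it is at least $f\log L$ where $f>eLM$. Also $eM<1$. Hence, for $L>1$,
$$\iint_{\{f>L\}}f(t)\le\iint_{\{f>eLM\}}f(t)\le\frac{H_0}{\log L}.\tag{1.3}$$

As in the theory of hydrodynamic limits [GS], we work with square roots. Put
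$$q=\sqrt{f'f_*'}-\sqrt{ff_*},\qquad \mathfrak d(t,x,v)=\iint Bq^2\,d\sigma\,dv_*.$$
We have $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ and $f'f_*'-ff_*=q^2+2q\sqrt{ff_*}$. Therefore
$$\iint\mathfrak d\,dx\,dv\le D,\qquad |Q(f,f)-\mathfrak d|\le2\sqrt{f\nu_f\,\mathfrak d}.\tag{1.4}$$

Constants may depend on $\kappa$, except in Sections 2 and 6.

## 2. Entropy production controls the Hellinger distance

Cercignani's conjectured linear inequality between entropy production and relative entropy is false [BC]. The following substitute needs no moment, smoothness or positivity assumption. In Sections 2 and 3, $\|\cdot\|$ is the $L^2$ norm.

**Proposition 5.** *For every nonnegative $g\in L^2(\mathbb R^3)$,*
$$\|g\|^2\operatorname{dist}(g,\mathcal G)^2\le50\iiint(g'g_*'-gg_*)^2\,d\sigma\,dv_*\,dv.$$

*Proof.* Assume $\|g\|=1$. For $R\in SO(3)$ define the orthogonal map of $\mathbb R^6$
$$U_R(v,v_*)=\tfrac12\big(v+v_*+R(v-v_*),\ v+v_*-R(v-v_*)\big).$$
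The Haar average $PF=\int F\circ U_R\,dR$ is an orthogonal projection on $L^2(\mathbb R^6)$. Put $\Delta(g)=\|(1-P)(g\otimes g)\|$ and $e=\operatorname{dist}(g,\mathcal G)\le1$. Then
$$2\Delta(g)^2=\int\|g\otimes g-(g\otimes g)\circ U_R\|^2dR=\iiint(g'g_*'-gg_*)^2.\tag{2.1}$$
We must show that $\Delta(g)\ge e/10$.

**Step 1: a spectral bound.** Let $m=\sqrt M$. We claim that
$$\|P(h\otimes m)\|^2\le\tfrac13\|h\|^2\quad\text{whenever } h\perp m,\ v_im,\ |v|^2m.\tag{2.2}$$
This is the classical eigenvalue computation of Wang Chang and Uhlenbeck for Maxwell molecules, which we recall.

Write $h=m\varphi$. The left side of (2.2) is $\langle\varphi,\mathcal K\varphi\rangle_{L^2(M)}$, where
$$\mathcal K\varphi(v)=\iint\varphi\Big(\frac{v+Rv}2+\frac{v_*-Rv_*}2\Big)M(v_*)\,dv_*\,dR.$$
The operator $\mathcal K$ is a self-adjoint contraction that does not raise the degree of a polynomial. So it preserves the space of Hermite polynomials of each degree $n$. It acts on leading homogeneous parts by $\varphi\mapsto\int\varphi(\frac12(v+|v|\sigma))\,d\sigma$.

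The vector $\frac12(v+|v|\sigma)$ has length $c|v|$, where $c$ is the cosine of its angle with $v$. The variable $c$ has law $2c\,dc$ on $[0,1]$. By the Funk–Hecke formula, the eigenvalue on $|v|^nY_l(v/|v|)$, for $l=n,n-2,\dots$, is
$$\lambda_{n,l}=2\int_0^1c^{n+1}P_l(c)\,dc,$$
where $P_l$ is the Legendre polynomial. The pairs $(0,0),(1,1),(2,0)$ correspond to the excluded functions. For the others, $\lambda_{2,2}=\frac14$, $\lambda_{3,1}=\frac13$, $\lambda_{3,3}=\frac18$, and $|\lambda_{n,l}|\le\frac2{n+2}\le\frac13$ when $n\ge4$. This proves (2.2).

**Step 2: the case $e\le\frac12$.** A nearest point of $\mathcal G$ exists, because unit Gaussians tend weakly to zero as $(u,\log\theta)\to\infty$. Translations and unitary dilations preserve $\Delta$ and $e$. We may therefore assume
$$g=am+h,\qquad \|h\|=e,\qquad a^2=1-e^2.$$
By minimality, $h$ satisfies the orthogonality conditions in (2.2).

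Now $P(m\otimes m)=m\otimes m$ and $P(m\otimes h)=P(h\otimes m)$. Hence
$$\|(1-P)(m\otimes h+h\otimes m)\|^2\ge2e^2-\tfrac43e^2=\tfrac23e^2.$$
Since $\|h\otimes h\|=e^2$, we obtain
$$\Delta(g)\ge e\Big(\sqrt{\tfrac23(1-e^2)}-e\Big)\ge\frac e5.$$

**Step 3: the case $e>\frac12$.** Let $f_s$ be the Ornstein–Uhlenbeck evolution of the probability density $g^2$, and let $g_s=\sqrt{f_s}$. The use of this flow for entropy production goes back to [CC, TV]. The path $g_s$ is continuous in $L^2$ and tends to $m$. So $\operatorname{dist}(g_s,\mathcal G)=\frac12$ for some $s$.

The Ornstein–Uhlenbeck semigroup on $\mathbb R^6$ preserves tensor products and commutes with each $U_R$. Like any Markov operator, it contracts the Hellinger distance. By (2.1) and Step 2,
$$\Delta(g)\ge\Delta(g_s)\ge\tfrac1{10}\ge\tfrac e{10}.\qquad\square$$

## 3. Three dimensions: proof of Theorem 2

When little entropy is produced, $\sqrt f$ nearly follows free transport. Free transport turns spatial variation into oscillation in velocity. Proposition 5 forbids such oscillation, so there can be little spatial variation. Lee [Le] uses a related mixing argument for $\log f$ under two-sided pointwise bounds.

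**Proposition 6.** *Let $0<\varepsilon\le1$ and $K\ge1$. Put*
$$T=K^{1/3}\varepsilon^{-11/6},\qquad\eta=\frac{\varepsilon^4}{KT},\qquad I=[s,s+T].$$
*If an admissible solution satisfies $\sup_{t\in I}\iint_{\{f>K\}}f\le\varepsilon$ and $\int_ID\le\eta$, then $\mathcal E(s)\le C_1\varepsilon$, where $C_1=C_1(\kappa)\ge1$.*

*Proof.* Let $g=\sqrt f$ and $(S_\tau h)(x,v)=h(x-\tau v,v)$. Set
$$R=\varepsilon^{-1/2},\qquad r=(\varepsilon/K)^{1/3},\qquad N=r^{-1}\varepsilon^{-1/2}.$$
Then $N=\varepsilon T$.

**Step 1: $g$ is nearly freely transported.** By (1.4), along almost every characteristic,
$$\frac d{dt}\sqrt{f+\alpha}\ge-\sqrt{\nu_f\mathfrak d}\qquad(\alpha>0).$$
Integrate from $s$ to $t\in I$ and let $\alpha\to0$. Then multiply by $\min(g(s),\sqrt K)\mathbf 1_{|v|\le R}$, which is at most $g(s)$, and integrate in $(x,v)$. This gives
$$\langle g(t),S_{t-s}g(s)\rangle\ge1-\varepsilon-\frac3{R^2}-\sqrt K\int_I\iint_{|v|\le R}\sqrt{\nu_f\mathfrak d}.$$
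Since $\int\nu_f\,dx\le\kappa(|v|+\sqrt3)$, the last term is at most $C\sqrt K R^2\sqrt{T\eta}=C\varepsilon$. Both $g(t)$ and $S_{t-s}g(s)$ have norm one, so
$$\|g(t)-S_{t-s}g(s)\|^2\le C\varepsilon\qquad(t\in I).\tag{3.1}$$

**Step 2: $g$ is nearly Gaussian in $v$.** For each $(t,x)$ put
$$\rho=\int f\,dv,\qquad \mathcal D=\int\mathfrak d\,dv,\qquad b=\tfrac{4\pi}3Kr^3+\int_{\{f>K\}}f\,dv,\qquad e=\operatorname{dist}(g(t,x,\cdot),\mathcal G).$$
Every velocity ball of radius $r$ carries mass at most $b$, and $\int b\,dx\le C\varepsilon$.

Split the integral in Proposition 5 at $|v-v_*|=r$. On the inner part use $q^2\le f'f_*'+ff_*$. We get
$$\rho e^2\le50\big(\mathcal D/(\kappa r)+2\rho b\big).$$
Since also $e^2\le\rho$, it follows that $e^2\le C\sqrt{\mathcal D/r}+Cb$. As $rT\ge1$ and $\eta\le\varepsilon^4$,
$$\frac1T\int_I\int e^2\,dx\,dt\le C\sqrt{\frac\eta{rT}}+C\varepsilon\le C\varepsilon.\tag{3.2}$$

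**Step 3: $g$ has little oscillation in $v$.** Let $\Pi$ be the Fourier projection in $v$ onto $\{|\xi|\le N\}$. Fix $(t,x)$, and let $m\in\mathcal G$ be nearest to $g(t,x,\cdot)$, with parameters $u,\theta$. Then $\|m\|^2\le\rho$. There are two cases.

* If $\theta\ge r^2$, then $\|(1-\Pi)m\|^2\le N^{-2}\|\nabla m\|^2\le3\rho/(4\theta N^2)\le\varepsilon\rho$.
* If $\theta<r^2$, then a fixed fraction of the mass of $m^2$ lies in $B_r(u)$. Hence $\|m\|^2\le C(e^2+b)$.

In both cases $\|(1-\Pi)g(t,x,\cdot)\|^2\le C(e^2+b+\varepsilon\rho)$. Integrating and using (3.1) and (3.2),
$$\frac1T\int_0^T\|(1-\Pi)S_\tau g(s)\|^2d\tau\le C\varepsilon.\tag{3.3}$$

**Step 4: phase mixing.** Write $g(s)=\bar g+\tilde g$, where $\bar g=\int g(s)\,dx$. The spatial Fourier modes are orthogonal, so (3.3) also holds with $\tilde g$ in place of $g(s)$.

The Fourier transform of $S_\tau h$ is $\hat h(n,\xi+2\pi\tau n)$, for $n\in\mathbb Z^3$. If $n\neq0$, the set $\{\tau:|\xi-2\pi\tau n|\le N\}$ has length at most $N/\pi$. Therefore
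$$\int_0^T\|\Pi S_\tau\tilde g\|^2d\tau\le N/\pi.$$
Since $S_\tau$ is unitary, $\|\tilde g\|^2\le N/(\pi T)+C\varepsilon\le C\varepsilon$.

By (3.1), $\|g(t)-\bar g\|^2\le C\varepsilon$ for all $t\in I$. Now square the inequality
$$\operatorname{dist}(\bar g,\mathcal G)\le\|\bar g-g(t,x,\cdot)\|+e(t,x)$$
and average over $I\times\mathbb T^3$. By (3.2), $\operatorname{dist}(\bar g,\mathcal G)^2\le C\varepsilon$. Finally, $\mathcal E(s)=\|\tilde g\|^2+\operatorname{dist}(\bar g,\mathcal G)^2$. $\square$

*Proof of Theorem 2.* We may assume $H_0>0$. Put $\varepsilon=\delta/C_1$, and suppose $K\geq 1$ satisfies $\sup_t\iint_{\{f>K\}}f\le\varepsilon$. By Proposition 6, $\mathcal E(s)>\delta$ implies $\int_s^{s+T}D>\eta$. Also $\int_0^\infty\int_s^{s+T}D\,dt\,ds\le TH_0$. Hence
$$|\{\mathcal E>\delta\}|\le TH_0/\eta=H_0K^{5/3}\varepsilon^{-23/3}.$$

For (i), take $K=e^{H_0/\varepsilon}$, which is allowed by (1.3). The bound is at most $\exp(C'(1+H_0)/\delta)$. The choice $\delta=2C'(1+H_0)/\log t$ makes it $\sqrt t$ and gives the time average; if this $\delta$ exceeds one there is nothing to prove.

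For (iii), take $K=\max\{1,(A/\varepsilon)^{1/(r-1)}\}$.

For (ii), we may assume $\mathcal E(t)$ is small. Let $m$ attain the infimum. Then $\|m\|\le1$ and $\|f-m^2\|_{L^1}\le2\sqrt{\mathcal E}$. Since $\iint_{|v|>4}f\le3/16$, the Maxwellian $m^2$ has mass more than $1/2$ in $\{|v|\le4\}$. This bounds its mean velocity and temperature from above, and hence its $k$-th moment. Hölder's inequality gives
$$\iint\langle v\rangle^2|f-m^2|\le C\mathcal E^{(k-2)/2k}.$$
So the mass, momentum and energy of $m^2$ are this close to $(1,0,3)$. Near that point, a Maxwellian is a Lipschitz function of its moments, with values in $L^1$. This proves (ii). $\square$

## 4. One space dimension: proof of Theorem 1

In this section $x\in\mathbb T$. We quote two results.

**(Z)** [Zh, Theorem 1.1 and Corollary 1.2]. If $p>6$ and $\langle v\rangle^pf_0\in L^\infty(\mathbb T\times\mathbb R^3)$, there is a unique global solution for which $n(t)=\|\langle v\rangle^pf(t)\|_\infty$ satisfies $n(t)\le n(0)e^{C(1+t)}$. It has a finite third moment, conserves energy and satisfies the H-theorem, so it is admissible.

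**(G)** [GMM, Theorem 5.3]. Let $\|h\|_*=\int\langle v\rangle^3\operatorname{ess\,sup}_x|h|\,dv$. There are $\varepsilon_*,\lambda_*,C>0$ such that every normalized datum with $\|f_0-M\|_*\le\varepsilon_*$ has a global nonnegative solution with $\|f(t)-M\|_*\le Ce^{-\lambda_*t}$.

The main task is to remove the growth in (Z). Lemmas 7 and 8 adapt Zhu's estimates, which build on the interaction functionals of Bony [Bo] and Cercignani [Ce]. There are two new points. The error term in the gain estimate involves only the part of $f$ above a high level, which makes it small. And the loss term damps along almost every characteristic, at a uniform rate.

### 4.1 Flux through a line

For a time interval $I$ write
$$\eta_I=\int_ID\,dt,\qquad J_I=\int_I\|Q(f,f)\|_{L^1}\,dt.$$

**Lemma 7.** *(a) Let $F(t,x,w)\ge0$ solve $(\partial_t+w_1\partial_x)F=S$, with $F\in C(I;L^1)$ and $\langle w\rangle F,\ S\in L^1$. For $a\in\mathbb R$ put $\Phi_a(t,x)=\int|w_1-a|F\,dw$. Then, for almost every $x$,*
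$$\Big|\int_I\Phi_a(t,x+ta)\,dt-\int_I\int_{\mathbb T}\Phi_a\,dy\,dt\Big|\le\sup_{t\in I}\|F(t)\|_{L^1}+\tfrac12\|S\|_{L^1}.$$

*(b) If $\eta_I\le1$, then $J_I\le C\sqrt{\eta_I(1+|I|)}$.*

*Proof.* Let $\psi$ be the periodic function equal to $\frac12-x$ on $(0,1)$. Then $|\psi|\le\frac12$ and $\psi'=\delta_0-1$. Define
$$V_a(t,x)=\iint\psi(x-y)\operatorname{sgn}(a-w_1)F(t,y,w)\,dy\,dw.$$
We have $|V_a|\le\frac12\|F(t)\|_{L^1}$ and
$$(\partial_t+a\partial_x)V_a=\Phi_a-\int_{\mathbb T}\Phi_a\,dy+\iint\psi(x-y)\operatorname{sgn}(a-w_1)S\,dy\,dw.\tag{4.1}$$
Integrating along the line $x+ta$ proves (a).

For (b), take $F=f$ and $a=v_1$. Multiply (4.1) by $f(t,x,v)$, integrate, and use the equation for $f$. This gives
$$\int_I\int|v_1-v_{*1}|ff_*\,dx\,dv\,dv_*\,dt\le1+2\sqrt3\,|I|+J_I.$$
Let $\mathcal A=\int_I\iint f\nu_f$, which is finite by (Z). We use $\int|\sigma_1|d\sigma=\frac12$, the pre-postcollisional change of variables, and $f'f_*'\le2ff_*+2q^2$:
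$$\mathcal A=2\kappa\int_I\int|v_1-v_{*1}|f'f_*'\le4\kappa\big(1+2\sqrt3\,|I|+J_I\big)+4\eta_I.$$
By (1.4), $J_I\le\eta_I+2\sqrt{\eta_I\mathcal A}$. Together these give $\mathcal A\le C(1+|I|)$, and then (b). $\square$

### 4.2 The gain term

Fix $v$. For $F\ge0$ and $\omega\in S^2$ let
$$a_F(\omega)=\int_0^\infty sF(v+s\omega)\,ds,\qquad R_F(\omega)=\int_0^\infty s^3F(v+s\omega)\,ds.$$
Write $v'=v+s\omega$ and $v_*'=v+re$, with $e\perp\omega$ a unit vector. With surface measure $d\omega$ and arc length $de$, we obtain the Carleman-type formulas
$$Q^+(F,G)(v)=\frac\kappa\pi\int_{S^2}\int_{S^2\cap\omega^\perp}a_F(\omega)a_G(e)\,de\,d\omega,\qquad\nu_F(v)=\kappa\int_{S^2}R_F\,d\omega.\tag{4.2}$$
The measure $de\,d\omega$ is symmetric in $(\omega,e)$. Moreover,
$$a_F(\omega)^2=2\int_0^\infty sF(v+s\omega)\int_0^srF(v+r\omega)\,dr\,ds\le\|F\|_\infty R_F(\omega).\tag{4.3}$$
By Cauchy–Schwarz,
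$$Q^+(F,G)\le2\sqrt{\|F\|_\infty\|G\|_\infty\,\nu_F\,\nu_G}.\tag{4.4}$$

**Lemma 8.** *For $p>6$ there are $\alpha\in(0,1)$, $\beta\in[\frac12,1)$ and $C_2$ with the following property. If $K>0$, $N\ge C_2K$ and $0\le f(w)\le N\langle w\rangle^{-p}$, then*
$$\langle v\rangle^pQ^+(f,f)(v)\le N\big(\beta\,\nu_f(v)+C_2\,h_K(v)\big),$$
*where*
$$h_K(v)=\int_{\langle w\rangle\ge\alpha\langle v\rangle}|w_1-v_1|\,\big(f(w)-K\langle w\rangle^{-p}\big)_+\,dw.$$

*Proof.* Since $p>6$, we can choose $\alpha$ so small that
$$\beta:=\max\Big\{\frac12,\ \frac4{(p-2)(1-\alpha)^{p/2+2}}\Big\}<1.$$
Put $F=f\mathbf 1_{\langle w\rangle\ge\alpha\langle v\rangle}$, $\ell=f-F$, $F_1=\min(F,K\langle w\rangle^{-p})$ and $F_2=F-F_1$. By symmetry,
$$Q^+(f,f)\le2Q^+(\ell,f)+2Q^+(F_1,F)+Q^+(F_2,F_2).$$

*First term.* Suppose $\ell(v+s\omega)\neq0$ and $e\perp\omega$. Then $s\ge(1-\alpha)\langle v\rangle$ and $|v\cdot e|=|(v+s\omega)\cdot e|\le\alpha\langle v\rangle$. Hence $\langle v+re\rangle^2\ge(1-\alpha)(\langle v\rangle^2+r^2)$, and
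$$a_f(e)\le\frac{N\langle v\rangle^{2-p}}{(p-2)(1-\alpha)^{p/2}}\le\frac\beta4N\langle v\rangle^{-p}s^2.$$
By (4.2), $2\langle v\rangle^pQ^+(\ell,f)\le\beta N\nu_\ell$.

*Second term.* We have $\|F\|_\infty\le N(\alpha\langle v\rangle)^{-p}$ and $\|F_1\|_\infty\le K(\alpha\langle v\rangle)^{-p}$. If $C_2\ge256\alpha^{-2p}$, then (4.4) gives
$$2\langle v\rangle^pQ^+(F_1,F)\le4\alpha^{-p}\sqrt{KN}\,\nu_F\le\tfrac14N\nu_F.$$

*Third term.* By symmetry, restrict (4.2) to $|e_1|\le|\omega_1|$ at the cost of a factor two. For fixed $\omega$, this part of the circle has length at most $C|\omega_1|$. Also $\int|\omega_1|R_{F_2}\,d\omega=h_K$. So (4.3) and Cauchy–Schwarz give
$$\langle v\rangle^pQ^+(F_2,F_2)\le CN\sqrt{\nu_Fh_K}\le\tfrac14N\nu_F+C_2Nh_K.$$

Add the three bounds and use $\nu_f=\nu_\ell+\nu_F$. $\square$

### 4.3 The uniform bound

Put $\varepsilon=(1-\beta)/4$. We choose three constants $T,K,\eta_0$, in that order. They depend only on $\kappa$, $p$ and an upper bound for $H_0$. Note that $H_0\le\log A+C$.

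**Choice of $T$.** By (1.3) with $L=e^{4H_0+1}$, the mass of $f(t)$ in any slab $\{|w_1-a|\le r\}$ is at most $\frac14+eLr$. Hence
$$\iint|w_1-a|f(t)\ge c_0>0\qquad\text{for all }t,a.$$
Choose $T$ so that $\kappa(c_0T-2)\ge1$. Lemma 7(a) with $F=f$ shows that, for almost every $(x,v)$,
$$\int_I\nu_f(t,x+tv_1,v)\,dt\ge1\qquad\text{if }|I|=T\text{ and }J_I\le1.\tag{4.5}$$

**Choice of $K$ and $\eta_0$.** By (1.3), for large $K$,
$$\mu_K:=\sup_t\iint\big(f-K\langle w\rangle^{-p}\big)_+\le\frac{H_0}{\log(K/C_p)}.$$
For fixed $v$, apply Lemma 7(a) with $a=v_1$ and
$$F=\mathbf 1_{\langle w\rangle\ge\alpha\langle v\rangle}\big(f-K\langle w\rangle^{-p}\big)_+.$$
Its source satisfies $|S|\le|Q(f,f)|$. On its support, $|w_1-v_1|\le(1+\alpha^{-1})\langle w\rangle$. By Cauchy–Schwarz, $\iint\langle w\rangle F\le2\sqrt{\mu_K}$. Thus, for $|I|\le T$,
$$\int_Ih_K(t,x+tv_1,v)\,dt\le CT\sqrt{\mu_K}+\mu_K+\tfrac12J_I.$$
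Take $K$ large and then, using Lemma 7(b), $\eta_0$ small. Whenever $|I|\le T$ and $\eta_I\le\eta_0$, we obtain
$$J_I\le1,\qquad C_2\int_Ih_K(t,x+tv_1,v)\,dt\le\varepsilon\quad\text{for a.e. }(x,v).\tag{4.6}$$

**One interval.** Let $I$ be such an interval, with left endpoint $s$. Put $\bar n(t)=\max\{n(t),C_2K\}$ and $N=\sup_I\bar n$, which is finite by (Z). By Lemma 8, the function $u(t)=\langle v\rangle^pf(t,x+tv_1,v)$ satisfies
$$u'\le-\nu_f\,(u-\beta N)+C_2Nh_K.$$
By (4.6), for $t\in I$,
$$u(t)\le\beta N+(n(s)-\beta N)_+\exp\Big(-\int_s^t\nu_f\Big)+\varepsilon N.\tag{4.7}$$
In particular $n(t)\le\max\{\beta N,n(s)\}+\varepsilon N$. Since $\beta+\varepsilon<1$, this forces
$$N\le\frac{\bar n(s)}{1-\varepsilon}.\tag{4.8}$$

If $|I|=T$, then (4.5) and (4.7) also give
$$n(s+T)\le\Big(\beta+\frac{1-\beta}2+\varepsilon\Big)N=(1-\varepsilon)N.$$
With (4.8), this yields
$$\bar n(s+T)\le\bar n(s).\tag{4.9}$$

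**All times.** Cut $[0,\infty)$ into consecutive intervals. End each one as soon as its length reaches $T$ or its entropy production reaches $\eta_0$. At most $H_0/\eta_0$ of these intervals are shorter than $T$. By (4.8) and (4.9),
$$\sup_{t\ge0}n(t)\le(1-\varepsilon)^{-1-H_0/\eta_0}\max\{A,C_2K\}.\tag{4.10}$$
This is the first assertion of Theorem 1.

### 4.4 Convergence

From now on $C$ may depend on $\kappa,p,A$. Let $z=|f-M|$. By (4.10), $z\le C\langle v\rangle^{-p}$, and $f$ has a uniformly bounded third moment.

Let $T_1\ge1$ and $0<\delta<1$. We claim that there is $s\le s_0(\kappa,p,A,T_1,\delta)$ such that
$$\|z(s)\|_{L^1}\le\delta,\qquad J_I\le\delta\quad\text{for }I=[s,s+T_1].$$
The set of $s$ violating the first condition has bounded measure, by Theorem 2(i) and (ii). The same holds for the second condition, by Lemma 7(b) and $\int_0^\infty\eta_{[s,s+T_1]}\,ds\le T_1H_0$. This proves the claim.

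Since $|(\partial_t+v_1\partial_x)z|\le|Q(f,f)|$, we have $\|z(t)\|_{L^1}\le2\delta$ on $I$. Hence $\iint\langle w\rangle z(t)\le4\sqrt\delta$. Fix a characteristic and put
$$\Phi(t)=\int|w_1-v_1|\,z(t,x+tv_1,w)\,dw.$$
For almost every $(x,v)$, Lemma 7(a) gives
$$\int_I\Phi\,dt\le CT_1\langle v\rangle\sqrt\delta.\tag{4.11}$$

At the point $(t,x+tv_1)$, Hölder's inequality gives
$$\int\langle w\rangle z\,dw\le\Phi^{1/3}\Big(\int|w_1-v_1|^{-1/2}\langle w\rangle^{3/2}z\,dw\Big)^{2/3}\le C\Phi^{1/3}.$$
So $\nu_z\le C\langle v\rangle\min\{1,\Phi^{1/3}\}$. By (4.4), along the characteristic,
$$\Big|\Big(\frac d{dt}+\nu_M\Big)(f-M)\Big|\le Q^+(z,f+M)+f\nu_z\le C\sqrt{\langle v\rangle\nu_z}.\tag{4.12}$$
Here $\nu_M\ge c\langle v\rangle$ with $c=c(\kappa)>0$. Combining (4.11) and (4.12),
$$z(s+T_1,x,v)\le C\min\big\{\langle v\rangle^{-p},\ e^{-cT_1}+T_1\langle v\rangle^{7/6}\delta^{1/12}\big\}.$$
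The function $\langle v\rangle^{3-p}$ is integrable. Taking $T_1$ large and then $\delta$ small therefore gives $\|f(s+T_1)-M\|_*\le\varepsilon_*$.

Let $\tilde f$ be the solution given by (G) from time $s+T_1$. It coincides with $f$, by Gronwall's lemma and the standard estimate
$$\frac d{dt}\iint\langle v\rangle^2|f-\tilde f|\le\int B\,|f-\tilde f|\,(f_*+\tilde f_*)\langle v_*\rangle^2\le\kappa\|f+\tilde f\|_*\iint\langle v\rangle^2|f-\tilde f|.$$
Together with (4.10), this gives $\|f(t)-M\|_*\le Ce^{-\lambda_*t}$ for all $t\ge0$.

It follows that $\nu_z\le C\langle v\rangle e^{-\lambda_*t}$. So (4.12) gives the $L^\infty$ decay, with $\lambda=\frac12\min\{\lambda_*,c\}$. Finally, $f\le C$ implies $f\log(f/M)-f+M\le C\langle v\rangle^2z$, which gives the entropy decay. $\square$

## 5. Slow relaxation: proof of Theorem 3

The datum consists of two thin, cold sheets of gas that slide past each other.

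**One sheet.** Fix $0\le F_0\in C_c^\infty(\mathbb R_X\times\mathbb R^3_V)$, even in $V$ and of mass $\frac12$. For $0\le\tau\le1/\Lambda$ let
$$W=\exp\big(-(2-\Lambda\tau)(1+X^2+|V|^2)\big).$$
Then
$$(\partial_\tau+V_1\partial_X)W\ge(\Lambda-2)\langle V\rangle^2W,\qquad Q^+(W,W)=\nu_WW\le C\langle V\rangle W.$$
So the bilinear Duhamel operators have norm $O(1/\Lambda)$ for the norm $\sup|F|/W$. For a fixed large $\Lambda$, the Kaniel–Shinbrot iteration [KS] gives a solution of
$$\partial_\tau F+V_1\partial_XF=Q(F,F),\qquad F(0)=F_0,$$
on $[0,1/\Lambda]$, with $0\le F\le Ce^{-X^2-|V|^2}$.

**Two sheets.** For small $\epsilon>0$ and $t\le1/(\Lambda\epsilon)$, the functions
$$f_\pm(t,x,v)=\epsilon^{-7}F\Big(\epsilon t,\ \frac{x_1\mp1/4}\epsilon,\ \frac{v\mp Ue_2}{\epsilon^2}\Big)$$
solve (1.1) for $x_1\in\mathbb R$. Let $f_0=f_+(0)+f_-(0)$, viewed on the torus. Choose $U\le\sqrt3$ so that $f_0$ is normalized. Then $H_0\le7\log(1/\epsilon)+C$.

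Let $0\le\chi\le1$ be smooth, equal to one near zero, and supported in $[-\frac1{40},\frac1{40}]$. Define on the torus
$$G=\mathbf 1_{|v|\le2}\sum_\pm\chi(x_1\mp\tfrac14)\,f_\pm.$$
Then $G(0)=f_0$ and $\int G\,dv\le C/\epsilon$. The function $G$ is supported over a fixed set $\Omega\subset\mathbb T^3$ of measure $\frac1{10}$.

The two summands have disjoint spatial supports. The cutoffs act only where $X^2+|V|^2\ge c\epsilon^{-2}$. The Gaussian bound on $F$ therefore shows that the residual $\mathcal R=(\partial_t+v\cdot\nabla_x)G-Q(G,G)$ satisfies
$$\|\langle v\rangle^2\mathcal R(t)\|_{L^1}\le Ce^{-c/\epsilon^2}.$$

**Stability.** We use a one-sided form of Lions's weak–strong argument [Li]. Let $f$ be any admissible solution with datum $f_0$. Put
$$z=(G-f)_+,\qquad y=(f-G)_+,\qquad Z(t)=\iint z.$$
The function $z$ is supported in $\{|v|\le2\}$. Moreover $\iint\langle v\rangle^2f\le4$ and $\iint\langle v\rangle^2G\ge4-Ce^{-c/\epsilon^2}$. Hence
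$$\iint\langle v\rangle^2y\le5Z+Ce^{-c/\epsilon^2}.\tag{5.1}$$

Since $f\ge G-z\ge0$, we have $Q^+(G,G)-Q^+(f,f)\le2Q^+(G,z)$. On $\{f<G\}$ we have $f\nu_f-G\nu_G\le G\nu_y$. So along almost every characteristic,
$$\frac{dz}{dt}\le|\mathcal R|+2Q^+(G,z)+G\nu_y.$$
Integrating and using (5.1),
$$Z(t)\le Ce^{-c/\epsilon^2}+\frac C\epsilon\int_0^tZ.$$
Thus $Z(t)\le C\exp(Ct/\epsilon-c/\epsilon^2)$.

For $t\le c'/\epsilon$, with $c'$ and $\epsilon$ small, (5.1) now shows that $f(t)$ has mass at most $\frac1{100}$ outside $\Omega\times\mathbb R^3$. For every $m\in\mathcal G$ of norm one,
$$\langle\sqrt{f(t)},m\rangle\le10^{-1/2}+10^{-1}<\tfrac12.$$
Hence $\mathcal E(t)\ge\frac34$. It remains to choose $\epsilon$ so that $7\log(1/\epsilon)+C=h$. $\square$

## 6. The thermal medium: proof of Theorem 4

We use the Wasserstein corrector that J. Lu [Lu] introduced for the linear Langevin equation. Its derivative involves only the balance of mass and momentum, to which $Q$ does not contribute.

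Let $(\rho,j,\mathsf P)=\int(1,v,v\otimes v)f\,dv$. The balance laws are, in distributions,
$$\partial_t\rho+\operatorname{div}j=0,\qquad\partial_tj+\operatorname{div}\mathsf P=\mathsf F:=\int b(v)f\,dv,\tag{6.1}$$
where $b(v)=\int(w-v)k(v,w)M(w)\,dw$. We have $|b|\le Ck_1\langle v\rangle^2$, and $\int bM=0$ by the symmetry of $k$.

Split $H=H_x+H_v$, with
$$H_x=\int\rho\log\rho,\qquad H_v=\iint f\log\frac f{\rho M}.$$
With $\varphi=f/M$, the entropy production of the medium is
$$\frac12\iiint k\,M(v)M(w)\,(\varphi(v)-\varphi(w))\log\frac{\varphi(v)}{\varphi(w)}\ge k_0\iint(f-\rho M)\log\frac f{\rho M}\ge k_0H_v.$$
The entropy production of $Q$ is nonnegative. So the entropy inequality gives
$$H(t)+k_0\int_s^tH_v\le H(s)\qquad(s\le t).\tag{6.2}$$
The proof of (a) uses only (6.1) and (6.2).

**Step 1: smooth moments.** Suppose first that $\rho,j,\mathsf P,\mathsf F$ are smooth and $\rho>0$. This step uses only (6.1).

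Write $j=\rho u$ and $\mathsf P=\rho(u\otimes u+\Theta)$. Gaussians minimize $\int f\log f$ among densities with given mean and covariance, so
$$2H_v\ge\int\rho\,\big(|u|^2+\operatorname{tr}\Theta-3-\log\det\Theta\big)\ge\int\rho|u|^2.\tag{6.3}$$

By the periodic Brenier–Caffarelli theorem [Co], the optimal map from $\rho(t)$ to Lebesgue measure on $\mathbb T^3$ is $x-\nabla\phi$. Here $\phi$ is smooth, periodic and of mean zero, and
$$\mathsf A:=I-\nabla^2\phi>0,\qquad\det\mathsf A=\rho,\qquad|\nabla\phi|\le\operatorname{diam}\mathbb T^3<1.$$
By uniqueness and the implicit function theorem, $\phi$ is also smooth in $t$.

Lebesgue measure on the unit cube is the image of the standard Gaussian under a $(2\pi)^{-1/2}$-Lipschitz bijection. So Talagrand's inequality [Ta] gives
$$\int\rho|\nabla\phi|^2\le H_x.\tag{6.4}$$
Define $\mathcal C=\int j\cdot\nabla\phi$. By (6.3) and (6.4), $|\mathcal C|\le H$. By (6.1),
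$$\mathcal C'=\int\mathsf P:(I-\mathsf A)+\int j\cdot\nabla\partial_t\phi+\int\mathsf F\cdot\nabla\phi.\tag{6.5}$$

Differentiate $\det\mathsf A=\rho$ in time. The cofactor matrix $\rho\mathsf A^{-1}$ is divergence free, so
$$\operatorname{div}(\rho\mathsf A^{-1}\nabla\partial_t\phi)=\operatorname{div}j.$$
Testing with $\partial_t\phi$ and using Cauchy–Schwarz gives $\int j\cdot\nabla\partial_t\phi\le\int\rho\,\mathsf Au\cdot u$.

Next, apply $s\ge1+\log s$ to the eigenvalues of $\Theta^{1/2}\mathsf A\Theta^{1/2}$. This gives
$$\Theta:\mathsf A\ge3+\log\det\Theta+\log\rho.$$
By (6.3), the first two terms of (6.5) therefore sum to at most
$$\int\rho\,\big(|u|^2+\operatorname{tr}\Theta-\Theta:\mathsf A\big)\le2H_v-H_x.$$

For the last term, recall that $\int bM=0$ and $|b|\le Ck_1\langle v\rangle^2$. So there is $\Lambda=\Lambda(k_1)$ such that
$$\Lambda\log\int e^{b\cdot\xi/\Lambda}M\,dv\le\tfrac12|\xi|^2\qquad(|\xi|\le1).$$
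Apply the Gibbs variational inequality at each $x$, with $\xi=\nabla\phi(x)$. With (6.4) this gives $\int\mathsf F\cdot\nabla\phi\le\Lambda H_v+\frac12H_x$.

Hence $\mathcal C'\le(2+\Lambda)H_v-\frac12H_x$, and so
$$\int_s^tH_x\le(4+2\Lambda)\int_s^tH_v+2H(s)+2H(t).\tag{6.6}$$

**Step 2: general solutions.** Let $f^\epsilon=(1-\epsilon)\tilde f^\epsilon+\epsilon M$, where $\tilde f^\epsilon$ is a mollification of $f$ at scale $\epsilon$, in $x$ and forward in $t$. The laws (6.1) are linear and hold for $M$. The energy of $f$ is bounded in terms of $H_0$. So $f^\epsilon$ has smooth moments and satisfies (6.6).

The functionals $H$ and $H_v$ are convex, invariant under translations in $x$, and zero at $M$. By (6.2),
$$H(f^\epsilon(t))\le H(f(s))\quad(t\ge s),\qquad\int_s^\infty H_v(f^\epsilon)\le H(f(s))/k_0.$$
Insert these bounds in (6.6). Let $\epsilon\to0$, using Fatou's lemma on the left, and then let $t\to\infty$. We obtain
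$$Y(s):=\int_s^\infty H\,dt\le\lambda^{-1}H(s),\qquad\lambda^{-1}=4+\frac{5+2\Lambda}{k_0}.$$
Thus $Y'\le-\lambda Y$, and $Y(s)\le\lambda^{-1}H_0e^{-\lambda s}$. Since $H$ is nonincreasing, $H(s+1/\lambda)\le\lambda Y(s)$. This proves $H(t)\le e^{1-\lambda t}H_0$. The $L^1$ bound is Pinsker's inequality. This proves (a).

**Step 3: DiPerna–Lions solutions.** The scheme of [DL] replaces $f_0$ by regular positive data whose entropies converge to $H_0$. It replaces $B$ by a truncated kernel divided by $1+\rho/n$. We also replace $k$ by $\min(k,n)$, with $n\ge k_0$.

The approximate solutions satisfy (6.1) and (6.2) with the same $k_0$ and $k_1$. So they obey the decay estimate with the same $\lambda$. The estimate passes to every weak $L^1$ limit, by lower semicontinuity of $H$. This proves (b). $\square$

That the scheme has a subsequence converging to a renormalized solution is the compactness theorem of [DL]. The medium does not affect its proof. It adds a fixed function of $v$ to the collision frequency, and a linear, weakly continuous term to the gain.

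## References

[AEP] L. Arkeryd, R. Esposito, M. Pulvirenti, The Boltzmann equation for weakly inhomogeneous data, *Comm. Math. Phys.* 111 (1987).

[BC] A. Bobylev, C. Cercignani, On the rate of entropy production for the Boltzmann equation, *J. Stat. Phys.* 94 (1999).

[BCL] M. Bisi, J. Cañizo, B. Lods, Entropy dissipation estimates for the linear Boltzmann operator, arXiv:1405.0366.

[Bo] J.-M. Bony, Solutions globales bornées pour les modèles discrets de l'équation de Boltzmann en dimension 1 d'espace, *Journées EDP* (1987).

[CC] E. Carlen, M. Carvalho, Strict entropy production bounds and stability of the rate of convergence to equilibrium for the Boltzmann equation, *J. Stat. Phys.* 67 (1992).

[Ce] C. Cercignani, A remarkable estimate for the solutions of the Boltzmann equation, *Appl. Math. Lett.* 5 (1992).

[Co] D. Cordero-Erausquin, Sur le transport de mesures périodiques, *C. R. Acad. Sci. Paris* 329 (1999).

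[De] L. Desvillettes, Convergence to equilibrium in large time for Boltzmann and B.G.K. equations, *Arch. Ration. Mech. Anal.* 110 (1990).

[DHWY] R. Duan, F. Huang, Y. Wang, T. Yang, Global well-posedness of the Boltzmann equation with large amplitude initial data, *Arch. Ration. Mech. Anal.* 225 (2017).

[DL] R. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations, *Ann. of Math.* 130 (1989); Global solutions of Boltzmann's equation and the entropy inequality, *Arch. Ration. Mech. Anal.* 114 (1991).

[DV] L. Desvillettes, C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, *Invent. Math.* 159 (2005).

[EP] J. Evans, A. Pilakoutas, Hypocoercivity for a thermostatted Boltzmann equation, arXiv:2611.07999.

[FG] J. Fröhlich, Z. Gang, Exponential convergence to the Maxwell distribution for some class of Boltzmann equations, arXiv:1011.4194.

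[GMM] M. Gualdani, S. Mischler, C. Mouhot, Factorization of non-symmetric operators and exponential H-theorem, *Mém. Soc. Math. Fr.* 153 (2017).

[GS] F. Golse, L. Saint-Raymond, The incompressible Navier–Stokes limit of the Boltzmann equation for hard cutoff potentials, arXiv:0808.0039.

[HJKLP] L. He, J.-C. Jiang, J.-I. Kim, D. Lee, S. Park, A kinetic concentration criterion for large-data Boltzmann dynamics, arXiv:2610.12093.

[KS] S. Kaniel, M. Shinbrot, The Boltzmann equation I: uniqueness and local existence, *Comm. Math. Phys.* 58 (1978).

[Le] D. Lee, Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations, arXiv:2611.23902.

[Li] P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II, *J. Math. Kyoto Univ.* 34 (1994).

[Lu] J. Lu, A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics, arXiv:2605.01933.

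[OA] OpenAI, Nonuniqueness for the periodic hard-sphere Boltzmann equation, preprint (2026), github.com/openai/math.

[Ta] M. Talagrand, Transportation cost for Gaussian and other product measures, *Geom. Funct. Anal.* 6 (1996).

[TV] G. Toscani, C. Villani, Sharp entropy dissipation bounds and explicit rate of trend to equilibrium for the spatially homogeneous Boltzmann equation, *Comm. Math. Phys.* 203 (1999).

[Uk] S. Ukai, On the existence of global solutions of mixed problem for non-linear Boltzmann equation, *Proc. Japan Acad.* 50 (1974).

[Zh] Y. Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one, arXiv:2612.02164.
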